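\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Rational homology disks and plane curves with three cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complement of a curve in the complex projective plane is a rational homology disk exactly when the curve is rational and cuspidal. We prove Palka's Negativity Conjecture for all such curves with at least three cusps. By the work of Palka and Pe\l ka this completes their classification: they form three series and two sporadic quintics, as Piontkowski conjectured. It also shows that they are rigid and unobstructed, as Flenner and Zaidenberg conjectured.
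\end{abstract}
\maketitle

\section{Introduction}

Rational homology disks enter four-dimensional topology through the rational blow-down, and the useful ones tend to come from algebraic geometry. Stipsicz, Szab\'o and Wahl \cite{SSW} asked which plumbings of spheres can be exchanged for such a disk, and found a strong combinatorial restriction. They constructed many examples by blowing up a plane curve until a subtree $D$ of its total transform spans the rational second homology of the ambient surface $Z$. The disk is then $Z-D$. The local question they raised, which surface singularities have a rational homology disk as a Milnor fiber, has now been answered by Bhupal--Stipsicz \cite{BS}, Park--Shin \cite{PS} and Beke--Park--Shin--Stipsicz \cite{BPSS}.

The global question is which curves in a projective surface have a rational homology disk as complement. It is open even in the plane. For a curve $C\subset\PP^2$, the surface $\PP^2-C$ has the rational homology of a point if and only if $C$ is irreducible and rational and all its singular points are \emph{cusps}, that is, locally irreducible. Curves with one or two cusps come in many families. Those with more cusps are scarce, and the following list contains all that have been found. We describe a cusp by its multiplicity sequence, omitting the final $1$'s and writing $m_k$ for $k$ copies of $m$.

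\begin{defn}\label{d:list}
Let $\mathcal L$ be the set of rational cuspidal curves whose degree $d$ and cusps are as in one of the following lines:
\begin{enumerate}
\item $d\ge4$, with cusps $(d-2)$, $(2_a)$, $(2_b)$, where $a\ge b\ge1$ and $a+b=d-2$;
\item $d=2k+3$, $k\ge2$, with cusps $(2k,2_k)$, $(3_k)$, $(2)$;
\item $d=3k+4$, $k\ge2$, with cusps $(3k,3_k)$, $(4_k,2_2)$, $(2)$;
\item $d=5$, with cusps $(2_2)$, $(2_2)$, $(2_2)$;
\item $d=5$, with cusps $(2_3)$, $(2)$, $(2)$, $(2)$.
\end{enumerate}
\end{defn}

The first two series are due to Flenner and Zaidenberg \cite{FZ2,FZ3} and the third to Fenske \cite{Fe}. The quintics are classical \cite{Na}. Piontkowski \cite{Pi} conjectured that there are no other curves with at least three cusps. This was known for curves with a point of multiplicity $d-2$ or $d-3$ \cite{FZ2,FZ3}. Tono \cite{To} bounded the number of cusps by eight, and Koras and Palka \cite{KP} proved that (5) is the only curve with four or more. The case of exactly three cusps remained open.

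\begin{thm}\label{t:class}
Every rational cuspidal plane curve with at least three cusps belongs to $\mathcal L$. Up to projective equivalence, it is determined by the multiplicity sequences of its cusps.
\end{thm}

Let $X_0\to\PP^2$ be the minimal embedded resolution of $C$, and let $D_0$ be the reduced total transform of $C$. Flenner and Zaidenberg \cite{FZ1,FZ2} conjectured that a curve with at least three cusps is rigid and unobstructed, in the following sense.

\begin{thm}\label{t:rigid}
If $C$ is a rational cuspidal plane curve with at least three cusps, then $H^i(X_0,T_{X_0}(-\log D_0))=0$ for all $i$. In particular $K_{X_0}\cdot(K_{X_0}+D_0)=0$.
\end{thm}

Both statements follow from our main result, which is the Negativity Conjecture of Palka \cite{Pa} for these curves.

\begin{thm}\label{t:main}
If $C$ is a rational cuspidal plane curve with at least three cusps, then $\kappa(K_{X_0}+\frac12D_0)=-\infty$.
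\end{thm}

Indeed, Palka and Pe\l ka \cite{PP1,PP2} classified the rational cuspidal curves whose complement is of log general type and which satisfy $\kappa(K_{X_0}+\frac12D_0)=-\infty$. They showed that each such curve is determined up to projective equivalence by its multiplicity sequences, and that it satisfies $H^i(T_{X_0}(-\log D_0))=0$ for all $i$. The curves in their list with at least three cusps are those of $\mathcal L$. The complement of a curve with at least three cusps is of log general type \cite{Wa}, so Theorem~\ref{t:main} implies Theorems~\ref{t:class} and~\ref{t:rigid}.

\begin{rem}
The idea of minimalizing the pair $(X_0,\frac12D_0)$ is Palka's \cite{Pa}, and Section~\ref{s:model} is a variant of his construction. The use of the Bogomolov--Miyaoka--Yau inequality for cuspidal curves goes back to \cite{ZO,Or,To}. The new ingredient is in Section~\ref{s:fields}. When $\chi(2K+D)>0$, Riemann--Roch produces a foliation tangent to the boundary whose canonical class is at most $2K+D$. Three cusps force every such foliation to have canonical degree at least two on the curve, and the minimal model leaves almost no room for this. The proof does not use \cite{KP}. We prove nothing about curves with one or two cusps.
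\end{rem}

The paper is organized as follows. In Section~\ref{s:model} we suppose that Theorem~\ref{t:main} fails, construct a minimal model, and divide the possibilities into three cases. Section~\ref{s:fields} contains the argument with foliations, and the first two cases are excluded in Section~\ref{s:AB}. In Section~\ref{s:bmy} we derive an estimate from the Bogomolov--Miyaoka--Yau inequality. It is used in Section~\ref{s:C} to exclude the last case.

\section{Minimal models}\label{s:model}

From now on $C$ is a rational cuspidal curve with cusps $P_1,\dots,P_c$, where $c\ge3$. \emph{We assume, for a contradiction, that a positive multiple of $2K_{X_0}+D_0$ is effective.}

The divisor $D_0$ is a tree of smooth rational curves. The strict transform $C_0$ of $C$ has valency $c$. Over $P_i$ there is exactly one $(-1)$-curve $H_i$, which has valency three and meets $C_0$. The other exceptional curves have self-intersection at most $-2$. The surface $S_0=\PP^2-C$ is affine, of log general type, and has Euler characteristic $e(S_0)=1$. We use two known facts.
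\begin{itemize}
\item A rationally acyclic smooth surface of log general type, such as $S_0$, contains no curve isomorphic to the affine line \cite{MT,GM}.
\item A surface of log general type has a finite automorphism group \cite{Ii}.
\end{itemize}

For a reduced connected curve $D$ on a smooth surface we put $L=2K+D$. For a component $A$ of $D$ we put $\beta(A)=2p_a(A)+A\cdot(D-A)$, so that
\begin{equation}\label{e:LA}
(K+D)\cdot A=\beta(A)-2,\qquad L\cdot A=K\cdot A+\beta(A)-2 .
\end{equation}
An ordinary double point of $D$ is called a \emph{crossing}. It is \emph{separating} if its removal disconnects $D$.

\subsection{Blowing down}
Consider any pair $(X,D)$ obtained from $(X_0,D_0)$ by successively blowing down $(-1)$-curves $A$ with $L\cdot A\le0$, the boundary being replaced by its image at each step. The points of $X$ over which $X_0\to X$ is not an isomorphism are the \emph{centers}.

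\begin{lem}\label{l:types}
Each step is of one of the following types:
\begin{enumerate}
\item[(a)] $A\not\subset D$, and $A$ meets $D$ transversally in two smooth points;
\item[(b)] $A\subset D$ and $\beta(A)=2$;
\item[(c)] $A\subset D$ and $\beta(A)=3$.
\end{enumerate}
Every center is a singular point of $D$, and no center is a separating crossing.
\end{lem}

\begin{proof}
We use induction on the number of steps. The complement of $D$ is an open subset of $S_0$, so it contains no complete curve and no affine line. If $A\not\subset D$, then $A\cdot D\le2$ therefore gives (a). The new crossing is not separating, because $D$ was connected.

If $A\subset D$, then $1\le\beta(A)\le3$. Suppose that $\beta(A)=1$, or that $\beta(A)=2$ and the image of $A$ is a separating crossing. Then all singular points of $D$ on $A$ are separating crossings, so $A$ contains no center. Hence $A$ comes from a $(-1)$-curve of valency at most two in $D_0$, and there is no such curve.
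\end{proof}

Let $n$ and $m$ be the numbers of steps of types (a) and (c), and let $\#D$ be the number of components of $D$.

\begin{lem}\label{l:basic}
The surface $S=X-D$ is affine and of log general type, with $e(S)=1$. We have $\#D=10-K^2+n$ and $p_a(D)=n+m$. A multiple of $L$ is effective, and the integer $p=\chi(\OO_X(L))$ is the same as on $X_0$. The curve $D$ has only simple (ADE) singularities. The number $\beta$ of a surviving component never decreases.
\end{lem}

\begin{proof}
The surface $S$ is obtained from $S_0$ by removing $n$ copies of $\mathbb C^*$. Let $\sigma\colon(X',D')\to(X,D)$ be one step. For types (a) and (c) we have $L'=\sigma^*L$ and $\sigma^*(K+D)=K'+D'+A$, and $p_a(D)=p_a(D')+1$. For type (b) we have $L'=\sigma^*L+A$ and $\sigma^*(K+D)=K'+D'$, and $p_a(D)=p_a(D')$. In particular $L'\ge\sigma^*L$, so the pair $(X,\frac12D)$ is Kawamata log terminal. This is equivalent to $D$ having simple singularities. The other assertions follow from the same formulas.
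\end{proof}

We now fix a sequence which begins with $H_1,\dots,H_c$ and cannot be continued. Thus
\begin{equation}\label{e:min}
m\ge c\ge3,\qquad L\cdot A\ge1\ \text{ for every $(-1)$-curve }A\subset X .
\end{equation}
After the first $c$ steps the image of $C_0$ has $\beta=2c$, so it is never blown down. We denote its image in $X$ by $B$. Then
\begin{equation}\label{e:betaB}
\beta(B)\ge2c\ge6 .
\end{equation}
Let $q_i\in B$ be the image of $H_i$.

Let $Y\to X$ be the minimal sequence of blow-ups after which the reduced total transform $D_Y$ of $D$ has only crossings. We may reorder the steps so that $X_0\to X$ factors through $Y$. Then $X_0\to Y$ consists of all $n$ steps of type (a) and some steps of type (b), and its centers are crossings. Over a simple singularity other than a crossing, $D_Y$ has exactly one component of valency three, which is a $(-1)$-curve. The curves $H_i$ are among these components. So the $q_i$ are distinct singular points of $D$ which are not crossings, and no center of $X_0\to Y$ lies on an $H_i$.

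\subsection{Twigs}
A \emph{twig} of a boundary is a chain $R_1,\dots,R_k$ of smooth rational components with $\beta(R_1)=1$ and $\beta(R_l)=2$ for $l>1$. Its \emph{tip} is $R_1$. By a \emph{$(-2)$-twig} of $D$ we mean a twig which is maximal among those consisting of $(-2)$-curves. It meets the rest of $D$ at one crossing, and the other component through that crossing is its \emph{carrier}.

\begin{lem}\label{l:carrier}
No component carries two $(-2)$-twigs. The curve $B$ is not a carrier and lies in no twig.
\end{lem}

\begin{proof}
The singular points of $D$ on a twig are separating crossings. By Lemma~\ref{l:types}, the map $X_0\to X$ is an isomorphism near the twig. The neighbors of $C_0$ are $(-1)$-curves, and with \eqref{e:betaB} this proves the second assertion. Suppose an exceptional curve of $X_0\to\PP^2$ carried two $(-2)$-twigs. At the moment when it is blown down, it would be a $(-1)$-curve meeting two exceptional $(-2)$-curves. This contradicts negative definiteness.
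\end{proof}

Let $t$ be the number of $(-2)$-twigs, $k_1,\dots,k_t$ their lengths, and $T$ their sum. Let $N$ be the $\mathbb Q$-divisor supported on $T$ with coefficient $(k+1-l)/(k+1)$ at the $l$-th curve of a twig of length $k$. Put
\[
M=\tfrac12(L-N),\qquad \delta=\sum_{i=1}^t\frac{k_i}{k_i+1}.
\]
Then $M$ and $K$ are orthogonal to all components of $T$, and $N^2=-\delta$.

\begin{lem}\label{l:nef}
The divisor $M$ is nef.
\end{lem}

\begin{proof}
The divisor $N$ is contained in the negative part of the Zariski decomposition of $L$. So if $M\cdot A<0$ for a curve $A$, then $A\not\subset T$ and $A+T$ is negative definite.

Suppose $A\subset D$. By \eqref{e:LA} and \eqref{e:min}, either $L\cdot A\ge1$, or $A$ is a $(-2)$-curve with $\beta=2$ or a $(-3)$-curve with $\beta=1$. In the first case $N\cdot A\le\frac12$ by Lemma~\ref{l:carrier}. In the other two cases $L\cdot A=0$ and $A$ is not a carrier. In all cases $M\cdot A\ge0$.

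Suppose $A\not\subset D$. Then $2K\cdot A+(D-N)\cdot A<0$, so $A$ is a $(-1)$-curve. By \eqref{e:min} we have $D\cdot A\ge3$, hence $N\cdot A>1$. When $T$ is contracted, each intersection of $A$ with the $l$-th curve of a twig of length $k$ raises $A^2$ by at least $l(k+1-l)/(k+1)$. The total increase is at least $N\cdot A>1$, which contradicts negative definiteness.
\end{proof}

\subsection{Numerical invariants}
Put $j=-K\cdot L=-2K\cdot M$. Riemann--Roch and the identity $D=L-2K$ give
\begin{equation}\label{e:num}
\begin{gathered}
L^2=2p-2-j,\qquad 4M^2=2p-2-j+\delta,\qquad p_a(D)=p+j+K^2,\\
(K+D)^2=p+p_a(D)-2,\qquad \#D=10+p+j-m .
\end{gathered}
\end{equation}
For a component $A$ of $D-T$, define its \emph{excess} $\lambda(A)$ to be $L\cdot A-1$ if $A$ is a carrier, and $L\cdot A$ otherwise. Since $M$ is nef, $\lambda(A)\ge0$. We have $L\cdot T=-t$ and $L\cdot D=2p-2+j$, so
\begin{equation}\label{e:excess}
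\sum_{A\subset D-T}\lambda(A)=2p-2+j .
\end{equation}
By Lemma~\ref{l:carrier}, $\lambda(B)=L\cdot B=2M\cdot B$.

\begin{lem}\label{l:j}
If $K^2\ge0$, then $j\ge0$. If $M^2>0$, then $h^0(K+L)=p-j$, and in particular $j\le p$. If $M^2>0$ and $K^2\ge0$, then $j\ge1$ and $j^2\ge4M^2K^2$.
\end{lem}

\begin{proof}
If $K^2\ge0$, then $-K$ is effective by Riemann--Roch, so $j\ge0$. Suppose $M^2>0$. Since $L=\lceil2M\rceil$, Kawamata--Viehweg vanishing gives $h^0(K+L)=\chi(K+L)=p-j$. The last assertion is the Hodge index theorem.
\end{proof}

There are three possibilities:
\begin{itemize}
\item[\textbf{(A)}] $p\le0$;
\item[\textbf{(B)}] $p\ge1$, and either $M^2=0$ or $p=1$;
\item[\textbf{(C)}] $p\ge2$ and $M^2>0$.
\end{itemize}
We shall exclude each of them, and this will prove Theorem~\ref{t:main}.

\section{Logarithmic vector fields}\label{s:fields}

The sheaf $T_X(-\log D)$ of vector fields tangent to $D$ is reflexive, hence locally free. Its determinant is $-(K+D)$. Put
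\[
\EE=T_X(-\log D)\otimes\OO_X(L),\qquad\text{so that}\qquad \det\EE=\OO_X(K+L).
\]

\begin{lem}\label{l:exist}
We have $h^0(\EE)\ge p$.
\end{lem}

\begin{proof}
Let $V$ be the dual of $T_X(-\log D)$, so that $\EE\cong V\otimes K$. The Jacobian sequence of $D$ gives $c_2(V)=e(X)+D\cdot(K+D)-\tau$, where $\tau$ is the total Tjurina number of $D$. The same expression with the total Milnor number in place of $\tau$ is $e(S)$. The two numbers agree for simple singularities, so $c_2(V)=1$. Riemann--Roch gives
\[
\chi(K)-\chi(V\otimes K)+\chi(\det V\otimes K)=c_2(V),
\]
that is, $\chi(\EE)=\chi(L)=p$. Finally $H^2(\EE)$ is dual to $H^0(T_X(-\log D))$, which vanishes because $S$ has a finite automorphism group.
\end{proof}

A nonzero section of $\EE$ with divisor of zeros $Z$ defines a saturated subsheaf $\OO_X(-Q)\subset T_X(-\log D)$, where $Q=L-Z$. The inequality in the next proposition is a form of the index theorem of Camacho and Sad \cite{CS}.

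\begin{prop}\label{p:fol}
If $\OO_X(-Q)$ is a saturated subsheaf of $T_X(-\log D)$, then $Q$ is pseudoeffective and $Q\cdot B\ge2$.
\end{prop}

\begin{proof}
Let $\OO(-Q_0)$ be the corresponding saturated subsheaf of $T_{X_0}(-\log D_0)$. By a theorem of Campana and P\u aun \cite{CP}, if the log canonical class of a simple normal crossing pair is pseudoeffective, then so is the determinant of every torsion-free quotient of its logarithmic cotangent bundle. Hence $Q_0$ is pseudoeffective, and so is its push-forward $Q$.

A local vector field tangent to the boundary vanishes at the singular points of the boundary. By Lemma~\ref{l:types}, a local section $\xi$ of $T_X(-\log D)$ therefore lifts to a vector field on $X_0$ tangent to $D_0$. If $\xi$ is defined near $q_i$, the lift restricts to a vector field on $H_i\cong\PP^1$ with three zeros, so it vanishes along $H_i$. Choose coordinates at $C_0\cap H_i$ with $C_0=\{x=0\}$ and $H_i=\{y=0\}$. The lift then has the form
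\[
y\,(f\,x\partial_x+g\,\partial_y)
\]
with $f,g$ holomorphic. As a section of $T_{X_0}(-\log C_0)$, it vanishes at $C_0\cap H_i$.

Put $\mathcal A=T_{X_0}(-\log C_0)|_{C_0}$. Restricting the pull-back of $\OO_X(-Q)$ to $C_0\cong\PP^1$, we get a map $\OO_{\PP^1}(-Q\cdot B)\to\mathcal A$. It is nonzero because the subsheaf is saturated, and it vanishes at $c$ points. Thus $\mathcal A$ contains a line bundle of degree $c-Q\cdot B$.

The bundle $\mathcal A$ is the Atiyah extension
\[
0\to\OO_{C_0}\to\mathcal A\to T_{C_0}\to0
\]
of the normal bundle of $C_0$. It is $\OO(1)^{\oplus2}$ if $C_0^2\ne0$, and $\OO\oplus\OO(2)$ if $C_0^2=0$. In the first case $Q\cdot B\ge c-1\ge2$. In the second case $Q\cdot B\ge c-2$ and $C_0$ is nef. Then $0\le(2K_{X_0}+D_0)\cdot C_0=c-4$, so again $Q\cdot B\ge2$.
\end{proof}

\begin{cor}\label{c:lambda}
If $p\ge1$, then $\lambda(B)\ge2$.
\end{cor}

\begin{proof}
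By \eqref{e:LA} and adjunction,
\begin{equation}\label{e:B2}
B^2=2p_a(B)+\beta(B)-4-\lambda(B).
\end{equation}
If $\lambda(B)\le1$, then $B$ is nef by \eqref{e:betaB}. Take a nonzero section of $\EE$, with divisor $Z$. Then $\lambda(B)=L\cdot B\ge(L-Z)\cdot B\ge2$, a contradiction.
\end{proof}

\section{The exclusion of Cases \textbf{(A)} and \textbf{(B)}}\label{s:AB}

\begin{prop}
Case \textbf{\upshape(A)} does not occur.
\end{prop}

\begin{proof}
We have $j\ge0$. This is Lemma~\ref{l:j} if $K^2\ge0$, and otherwise it follows from $j=p_a(D)-p-K^2$. Since $M^2\ge0$, formula \eqref{e:num} gives $\delta\ge2+j$. Count the curves in $T$, the carriers, and $B$. By Lemma~\ref{l:carrier} and the inequality $k+1\ge4k/(k+1)$,
\[
\#D\ge1+\sum_{i=1}^t(k_i+1)\ge1+4\delta\ge9+4j .
\]
But $\#D=10+p+j-m\le7+j$.
\end{proof}

\begin{prop}
Case \textbf{\upshape(B)} does not occur.
\end{prop}

\begin{proof}
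Suppose first that $M^2>0$, so that $p=1$. Then $j\le1$ by Lemma~\ref{l:j}, and \eqref{e:excess} gives $\lambda(B)\le1$. This contradicts Corollary~\ref{c:lambda}.

Suppose now that $M^2=0$. We have $M\cdot B>0$ by Corollary~\ref{c:lambda}. Also $M\cdot L=2M^2=0$, so $2K\cdot M=-D\cdot M<0$. Hence $M$ is proportional to the fiber $F$ of a $\PP^1$-fibration of $X$. By \eqref{e:num},
\[
2M\equiv\tfrac j2F=\big(p-1+\tfrac\delta2\big)F .
\]
The curve $B$ is horizontal and $T$ is vertical. Thus $L\cdot F=0$ and $D\cdot F=4$.

A vertical $(-1)$-curve $A$ satisfies $N\cdot A=L\cdot A\ge1$, so it meets two components $R,R'$ of $T$. The fiber containing it is then $R+2A+R'$, and $R,R'$ are $(-2)$-twigs of length one. Hence $\delta$ is the number of singular fibers, and $t=2\delta$. By Lemma~\ref{l:carrier} the curve $A$ is not in $D$, so all carriers are horizontal. They are distinct from each other and from $B$. Therefore
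\[
F\cdot B\le4-2\delta .
\]

On a general fiber there is an exact sequence
\[
0\to T_F(-\log(D\cap F))\to T_X(-\log D)|_F\to\OO_F\to0 .
\]
The first term has degree $-2$ and $L\cdot F=0$, so $h^0(\EE|_F)\le1$. By Lemma~\ref{l:exist}, some nonzero section of $\EE$ vanishes on $p-1$ general fibers. Write its divisor as $Z=(p-1)F+Z'$ with $Z'$ effective, and put $Q=L-Z$. Since $Q$ is pseudoeffective, $Z'\cdot F=-Q\cdot F\le0$. So $Z'$ is vertical and $Z'\cdot B\ge0$. Now $Q\equiv\frac\delta2F+N-Z'$ gives
\[
Q\cdot B\le\tfrac\delta2\,F\cdot B\le\delta(2-\delta)\le1,
\]
which contradicts Proposition~\ref{p:fol}.
\end{proof}

\section{An estimate from the Bogomolov--Miyaoka--Yau inequality}\label{s:bmy}

By Lemma~\ref{l:types}, every maximal twig $U$ of $D_Y$ is the isomorphic image of a twig of $D_0$. It lies over one of the cusps, and its curves have self-intersections $-b_1,\dots,-b_k\le-2$, starting from the tip. Let $d(U)$ be the absolute value of the determinant of its intersection matrix, and put
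\[
\ind(U)=\frac{d(U-\text{first curve})}{d(U)},\qquad
\overline{\ind}(U)=\frac{d(U-\text{last curve})}{d(U)} .
\]
Both numbers are at least $1/d(U)$, and $\ind(U)\ge1/b_1$. If $b_1=2$ and $k\ge2$, then $\ind(U)\ge\frac12+\frac1{2d(U)}$. Define
\[
w(U)=\begin{cases}
\ind(U)-\dfrac1{2d(U)}+\dfrac14\overline{\ind}(U)&\text{if $U$ meets some $H_i$,}\\[6pt]
\ind(U)&\text{otherwise,}
\end{cases}
\]
and
\[
\kappa_i=\frac14+\sum_{U\text{ over }P_i}w(U).
\]

\begin{prop}\label{p:bmy}
We have $p+n+\sum_{i=1}^c\kappa_i\le5$.
\end{prop}

\begin{proof}
Let $\psi\colon Y\to Y'$ contract the maximal twigs of $D_Y$, and put $\Delta=\psi_*(D_Y-\frac12\sum H_i)$. The pair $(Y',\Delta)$ is log canonical. A multiple of $K_{Y'}+\Delta$ is effective, because $\Delta\ge\frac12\psi_*D_Y$. For such a pair, Langer \cite{La} proves
\[
(K_{Y'}+\Delta)^2\le3e_{\rm orb}(Y',\Delta).
\]
Put $x_i=1-\sum1/d(U)$ and $y_i=1-\sum\overline{\ind}(U)$, the sums being over the twigs which meet $H_i$. The divisor $\Pi=K_{Y'}+\psi_*D_Y$ satisfies $\Pi\cdot\psi_*H_i=x_i$, and $(\psi_*H_i)^2=-y_i$. Formula \eqref{e:num} applied to $D_Y$, which has arithmetic genus $n$, gives $\Pi^2=p+n-2+\sum_U\ind(U)$. So
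\[
(K_{Y'}+\Delta)^2=p+n-2+\sum_U\ind(U)-\sum_i\big(x_i+\tfrac14y_i\big).
\]
In the orbifold Euler number, points on components of coefficient one have weight zero. A smooth point of $Y'$ on $\psi_*H_i$ alone has weight $\frac12$, and the image of a twig $U$ meeting $H_i$ has weight $1/(2d(U))$. Hence $e_{\rm orb}=e(S)-\frac12\sum x_i$. Substituting gives the result.
\end{proof}

Call $P_i$ \emph{untouched} if none of the $n$ curves of type (a), viewed on $X_0$, meets the exceptional divisor over $P_i$. Each of these curves meets $D_0$ in two points, so at least $c-2n$ cusps are untouched. Over an untouched cusp, $D_Y$ agrees with $D_0$. Let $u_i$ be the number of $(-2)$-twigs of $D$ over $P_i$, so that $\sum u_i=t$.

\begin{lem}\label{l:cost}
\begin{enumerate}
\item We have $\kappa_i\ge\frac14+\frac12u_i$, and $\kappa_i>\frac14$ if $D_Y$ has a twig over $P_i$.
\item If $P_i$ is untouched, then $\kappa_i>\frac23$.
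\item Suppose $P_i$ is untouched and the components of $D$ over $P_i$ have total excess at most $2$. Then $\kappa_i\ge\frac78$. Moreover $\kappa_i>\frac{17}{16}$ if $u_i\ge1$, and $\kappa_i\ge\frac32$ if $u_i\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
We always have $w(U)\ge\ind(U)-\frac1{4d(U)}\ge\frac34\ind(U)$. Suppose $U$ contains a $(-2)$-twig of $D$. If $U$ meets $H_i$, it also contains the carrier and so has length at least two. Whether or not it meets $H_i$, we get $w(U)\ge\frac12$. This proves (1).

Let $P_i$ be untouched. The first branching curve over $P_i$ meets two twigs with coprime determinants $2\le a<b$. Put $r=b/a$ and $\theta=\lceil r\rceil-r\ge1/a$. The values of $\ind$ on these twigs are $\theta$ and $1-1/r$ respectively. So their tips are $(-2)$-curves exactly when $\theta\ge\frac12$, respectively $r>2$. Their total contribution is
\[
I(r)=\lceil r\rceil-r+1-1/r>\tfrac12 .
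\]
The function $I$ decreases on each interval between consecutive integers.

\emph{One Puiseux pair.} Both twigs meet $H_i$, and
\begin{equation}\label{e:onepair}
\kappa_i=I(r)+\frac12-\frac1{2a}-\frac1{2b}-\frac1{4ab}>I(r)+\frac12-\frac1a .
\end{equation}
A twig of $D_0$ which consists of $(-2)$-curves and meets $H_i$ is completely blown down in $X$. Indeed, it comes from the last blow-ups over $P_i$, whose centers are points of multiplicity at most three on the boundary.

For $(a,b)=(2,3)$ we get $\kappa_i=\frac78$ and $u_i=0$.

Let $r<2$ and $a\ge3$. Then $\kappa_i>\frac72-r-\frac1r-\frac1a$. Using $r\le2-\frac1a$ we get $\kappa_i>\frac32-\frac a{2a-1}\ge\frac9{10}$. If $u_i\ge1$, then $r\le\frac32$, so either $(a,b)=(3,4)$ or $a\ge4$. In both cases $\kappa_i>\frac{13}{12}$.

Let $r>2$. Then $\kappa_i>\frac32-\frac1r+(\theta-\frac1a)$, which is at least $\frac{15}{14}$ when $r\ge\frac73$. When $r<\frac73$ we have $a\ge4$ and $\theta>\frac23$, so the same bound holds.

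Finally let $u_i=2$. Then $r>2$. The twig of determinant $a$ has a $(-2)$-curve as its tip but does not consist of $(-2)$-curves, so $a\ge5$ and $\theta\ge\frac12+\frac1{2a}$. It follows that $I(r)\ge\frac{11}{10}+\frac3{8a}$. With $b>2a$, the equality in \eqref{e:onepair} gives $\kappa_i>\frac85-\frac3{8a}-\frac1{8a^2}>\frac32$.

This proves (2) and (3) for one pair.

\emph{Several Puiseux pairs.} There are at least three twigs over $P_i$, and the first two do not meet $H_i$. So $\kappa_i>\frac14+I(r)>\frac34$, which proves (2).

For (3), let $R$ be the tip of one of these twigs. We claim that $-R^2\le3+\lambda$ on $Y$, where $\lambda$ is the excess of the image of $R$ in $X$. Here we put $\lambda=0$ if that image is a point or lies in $T$. The claim follows from \eqref{e:LA} if the image does not contain $q_i$.

Otherwise, note that only one twig meets $H_i$. The singularity of $D$ at $q_i$ is therefore of type $D_l$ or $E_7$, and $B$ is a branch attached to $H_i$. If $R$ is exceptional over $q_i$, then $-R^2\le3$. If not, the image $\bar R$ is a smooth branch at $q_i$, and the resolution of such a singularity blows up at most $\beta(\bar R)-1$ points of $\bar R$. So $-R^2\le-\bar R^2+\beta(\bar R)-1=3+\lambda$. The claim is proved.

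Thus every twig over $P_i$ has $\ind\ge\frac15$, and any two have total $\ind$ at least $\frac12$. Hence $\kappa_i>\frac14+\frac12+\frac3{20}>\frac78$. If $u_i\ge1$, then $\kappa_i\ge\frac14+\frac12+\frac38>\frac{17}{16}$. If $u_i\ge2$, we count the $(-2)$-curves among the tips of the first two twigs.
\begin{itemize}
\item If there are two, then $I(r)\ge I(\frac52)=\frac{11}{10}$, and $\kappa_i\ge\frac14+\frac{11}{10}+\frac3{20}=\frac32$.
\item If there is one, then $r\le\frac32$, or $r>2$ and $\theta\ge\frac15$. In either case $I(r)\ge\frac56$. A later twig has $w\ge\frac12$, so $\kappa_i>\frac32$.
\item If there is none, then two later twigs have $w\ge\frac12$, so $\kappa_i>\frac32$.\qedhere
\end{itemize}
\end{proof}

\begin{cor}\label{c:p2}
In Case \textbf{\upshape(C)} we have $p=2$, $j\in\{1,2\}$ and $t\le1$. The components of $D$ other than $B$ have total excess at most $j$.
\end{cor}

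\begin{proof}
By parts (1) and (2) of Lemma~\ref{l:cost}, the sum $\sum\kappa_i$ exceeds $2$ if $n=0$, exceeds $1$ if $n=1$, and is always positive. So $n+\sum\kappa_i>2$, and Proposition~\ref{p:bmy} gives $p=2$.

By Lemma~\ref{l:j} we have $j\le2$. If $j\le0$, then $K^2=p_a(D)-2-j\ge1$, contrary to the same lemma. The assertion on the excess follows from \eqref{e:excess} and Corollary~\ref{c:lambda}. In particular, Lemma~\ref{l:cost}(3) applies to every untouched cusp.

Suppose that $t\ge2$. We show that $n+\sum\kappa_i>3$, contrary to Proposition~\ref{p:bmy}.

If $n\ge2$, then $\sum\kappa_i\ge\frac34+1$.

If $n=0$, then all cusps are untouched. Either two of them have $u_i\ge1$, and $\sum\kappa_i>2\cdot\frac{17}{16}+\frac78=3$. Or one has $u_i\ge2$, and $\sum\kappa_i\ge\frac32+2\cdot\frac78>3$.

If $n=1$, let $P_1$ be untouched. For $u_1=0$ we get $\sum\kappa_i\ge\frac78+\frac12+1$, and for $u_1=1$ we get $\sum\kappa_i>\frac{17}{16}+\frac12+\frac12$. For $u_1\ge2$ we get $\sum\kappa_i>\frac32+\frac12$. This last inequality is strict because $D_0$ has at least four tips over the other cusps, and at least two of them remain tips of $D_Y$.
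\end{proof}

\section{The exclusion of Case \textbf{(C)}}\label{s:C}

We now have $p=2$, $t\le1$ and $4M^2=2-j+\delta>0$. We treat the two values of $j$ separately.

\begin{prop}
The case $j=2$ does not occur.
\end{prop}

\begin{proof}
Here $4M^2=\delta>0$, so $t=1$ and $\delta<1$. The divisor $F=L-T$ satisfies $F^2=0$ and $K\cdot F=-2$. It is effective by Riemann--Roch, and $2M=F+(T-N)$ with $T-N$ effective.

By Lemma~\ref{l:exist}, $\EE$ has two linearly independent sections. Their wedge product lies in $H^0(K+L)$, which is zero by Lemma~\ref{l:j}. So they lie in the same saturated subsheaf $\OO_X(Z)\subset\EE$, and $h^0(Z)\ge2$. Let $W\ne0$ be the moving part of $|Z|$. It is nef. Since $Q=L-Z$ is pseudoeffective,
\[
0\le F\cdot W\le2M\cdot W\le2M\cdot Z\le2M\cdot L=\delta<1 .
\]
Hence $F\cdot W=0$. By the Hodge index theorem, $W^2=0$ and $W$ is proportional to $F$. Thus $|W|$ defines a fibration. As $K\cdot F=-2$, its general fiber is rational and has class $F$.

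We may therefore write $Z=F+Z'$ with $Z'$ effective, and then $Q=T-Z'$. The divisor $T$ is negative definite and $Q$ is pseudoeffective, so $Z'\le T$. Since $B$ is disjoint from $T$, we get $Q\cdot B=0$. This contradicts Proposition~\ref{p:fol}.
\end{proof}

Assume from now on that $j=1$. Then $K^2=p_a(D)-3\ge0$, and Lemma~\ref{l:j} gives $(1+\delta)K^2\le1$. So $K^2$ is $0$ or $1$.

Call a component of $D-B-T$ \emph{special} if it is a carrier or has positive excess, and \emph{plain} otherwise. By Corollary~\ref{c:p2} there is at most one carrier, and at most one component of $D-B$ with positive excess. By \eqref{e:min}, every $(-1)$-curve in $D-B$ is special. A plain component is orthogonal to $M$, so it has negative square. By \eqref{e:LA} it is a $(-2)$-curve with $\beta=2$ or a $(-3)$-curve with $\beta=1$.

We shall use the following observation. If $m=3$, then $c=3$ and the only steps of type (c) are the first three. In this case $q_1,q_2,q_3$ are the only singular points of $D$ other than crossings. Each of them is an ordinary triple point, a tacnode or an ordinary cusp.

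\begin{prop}
The case $j=1$, $K^2=0$ does not occur.
\end{prop}

\begin{proof}
Here $n=0$, $m=3$, $\beta(B)=6$ and $\#D=10$. There is a birational morphism $X\to\PP^2$ with exceptional divisor $D-B$.

If $q_i$ is an ordinary cusp, no component of $D$ lies over $P_i$. Otherwise $B$ is smooth at $q_i$, and there is a unique $(-1)$-curve $\Theta_i$ over $P_i$. It is special, and it meets the rest of $D$ with multiplicity two at $q_i$. There are at most two special components, so at most two cusps have components of $D$ over them.

Suppose two special components lie over the same cusp. Then $t=1$ and $\lambda(B)=2$, and the other two points $q_i$ are ordinary cusps of $B$. So $B^2=4$ by \eqref{e:B2}. The Hodge index theorem gives $4=(2M\cdot B)^2\ge(1+\delta)B^2>4$, which is absurd.

Hence, whenever $\Theta_i$ exists, it is the only special component over $P_i$. By \eqref{e:min} we have $\beta(\Theta_i)\ge4$, so $\Theta_i$ meets two other exceptional curves away from $q_i$. It meets no more than two. Each of the two resulting branches is a chain of $(-2)$-curves, possibly empty and possibly followed by one $(-3)$-curve.

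The whole configuration blows down to a smooth point. An exceptional $(-1)$-curve cannot meet two exceptional $(-2)$-curves, so one branch is a single $(-3)$-curve. The other branch then begins with a $(-2)$-curve. Blowing down $\Theta_i$ and applying the same rule, we see that this branch has at most two curves. So there are at most four components over $P_i$. Thus $\#D\le1+4+4<10$, a contradiction.
\end{proof}

\begin{prop}
The case $j=1$, $K^2=1$ does not occur.
\end{prop}

\begin{proof}
Here $\delta=0$, and equality holds in the Hodge index theorem, so $L\equiv-K$. We have $n+m=4$ and $\#D=9+n$. By \eqref{e:LA}, every component $A$ of $D$ satisfies
\begin{equation}\label{e:dP}
\beta(A)=2L\cdot A+2 .
\end{equation}
So the components of $D-B$ are $(-2)$-curves with $\beta=2$, except possibly for one curve $G$ with $L\cdot G=1$ and $\beta(G)=4$.

Suppose $n=0$. Then $D-B$ is the exceptional divisor of a morphism $X\to\PP^2$. It has eight components, and only $G$ can be a $(-1)$-curve. So it is a chain consisting of $G$ followed by seven $(-2)$-curves, and it lies over a single cusp. The curve $B$ meets this chain at one point only, which lies on $G$. The last curve of the chain then has $\beta=1$, a contradiction.

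So $n=1$ and $m=3$, and $D-B$ has nine components. A $(-2)$-curve of $D$ through a point $q_i$ meets the rest of $D$ only there, and there are at most six such curves. Hence some $(-2)$-curve of $D$ contains no $q_i$. Consider a maximal chain of such curves. Its two ends are attached to $B$ or $G$ at crossings.

The image in $X$ of the exceptional divisor over $P_i$ is connected and contains $q_i$. So every component of $D-B$ is joined within $D-B$ to some $q_i$. It follows that $G$ exists, meets the chain, and passes through one of these points, say $q_1$.

Now $\lambda(B)=2$, so $\beta(B)=6$ by \eqref{e:dP}. Each $q_i$ contributes at least two to $\beta(B)$, so $B$ contains no crossing. Both ends of the chain are therefore attached to $G$. As $\beta(G)=4$, the curve $G$ has a single branch at $q_1$ and contains no other $q_i$.

The curve $G$ and the chain form the unique cycle of $D_Y$. This cycle avoids the strict transform of $B$, so it lies over $P_1$. Hence $P_2$ and $P_3$ are untouched, and $\kappa_2,\kappa_3\ge\frac78$. Of the three branches of $D_Y$ at $H_1$, one leads to $B$, one leads to $G$, and the third is a twig. So $\kappa_1>\frac14$. Altogether
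\[
p+n+\sum\kappa_i>2+1+\tfrac14+\tfrac74=5,
\]
which contradicts Proposition~\ref{p:bmy}.
\end{proof}

All three cases have now been excluded. This proves Theorem~\ref{t:main}, and with it Theorems~\ref{t:class} and~\ref{t:rigid}.

\end{document}
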